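\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true, citecolor=blue}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Real}{Re}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[The equality case of Hopf's conjecture]{The equality case of Hopf's conjecture for K\"ahler manifolds with nonpositive curvature}
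\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a compact K\"ahler manifold with nonpositive sectional curvature has Euler characteristic zero only if its universal cover has a Euclidean factor. More generally, the signed Euler characteristic is positive whenever the bisectional curvature is nonpositive and the holomorphic sectional curvature is negative at one point. The proof replaces \(L^2\)-methods by the Hodge theory of a nef class on the projectivized tangent bundle. It also gives strict inequalities for singular subvarieties, perverse sheaves and branched covers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

In this paper, manifolds are connected, varieties are irreducible and defined over \(\C\), and homology and cohomology have real coefficients.

Our purpose is to determine when equality holds in Hopf's conjecture for K\"ahler manifolds. The conjecture predicts that a closed Riemannian manifold of dimension \(2n\) satisfies \((-1)^n\chi\ge0\) if its sectional curvature is nonpositive, and \((-1)^n\chi>0\) if it is negative. For K\"ahler metrics, Gromov \cite{Gromov} proved the second statement by studying \(L^2\)-harmonic forms on the universal cover. Jost-Zuo \cite{JZ} and Cao-Xavier \cite{CX} extended his vanishing theorem to nonpositive curvature. This gives the first statement, which also follows from the work of Demailly-Peternell-Schneider \cite{DPS} on nef vector bundles.

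\begin{thm}[Hopf's conjecture for K\"ahler manifolds]
\label{thm: Hopf}
Let \(X\) be a compact K\"ahler manifold of complex dimension \(n\) with nonpositive sectional curvature. Then \((-1)^n\chi(X)\ge0\), and the inequality is strict if the sectional curvature is negative.
\end{thm}

Negative curvature is far from necessary for strict inequality, as products of curves and Hermitian locally symmetric spaces show. The visible reason for \(\chi(X)\) to vanish is a Euclidean factor in the universal cover, and one would like to know whether it is the only one. For Riemannian manifolds it is not: a product of two closed hyperbolic \(3\)-manifolds has \(\chi=0\), although its Ricci curvature is negative. We show that nothing of this kind happens for K\"ahler manifolds.

\begin{defn}
The Ricci curvature, or the holomorphic sectional curvature, of a K\"ahler metric is \textit{quasi-negative} if it is nonpositive everywhere, and negative in all directions at some point.
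\end{defn}

\begin{thm}
\label{thm: main}
Let \(X\) be a compact K\"ahler manifold of dimension \(n\ge1\) with nonpositive sectional curvature. The following are equivalent.
\begin{enumerate}
\item \((-1)^n\chi(X)>0\).
\item The Ricci curvature is quasi-negative.
\item The canonical bundle \(K_X\) is ample.
\item The universal cover of \(X\) has no Euclidean de Rham factor.
\end{enumerate}
\end{thm}

The equivalence of (2), (3) and (4), and the fact that (1) implies them, come from the structure theorem of Wu-Zheng \cite{WZ} and Liu \cite{Liu}, recalled as Theorem \ref{thm: Liu}. The new assertion is that they imply (1). For surfaces this follows from the Miyaoka-Yau inequality. In higher dimensions it is predicted by the following complex analogue of Hopf's conjecture.

\begin{conj}[Li-Zheng \cite{LZ}]
\label{conj: LZ}
A compact K\"ahler manifold \(X\) of dimension \(n\) with nonpositive bisectional curvature and quasi-negative Ricci curvature satisfies \((-1)^n\chi(X)>0\).
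\end{conj}

Thus Theorem \ref{thm: main} proves Conjecture \ref{conj: LZ} for metrics of nonpositive sectional curvature. We deduce it from a result which involves only the bisectional curvature.

\begin{thm}
\label{thm: bisectional}
Let \(X\) be a compact K\"ahler manifold of dimension \(n\ge1\) with nonpositive bisectional curvature and quasi-negative holomorphic sectional curvature. Then \((-1)^n\chi(X)>0\). In fact, every Chern number of \(\Omega_X\) is positive.
\end{thm}

These are the hypotheses under which Brunebarbe-Klingler-Totaro \cite{BKT} proved that \(\Omega_X\) is big, that is, that its top Segre number is positive. We do not prove Conjecture \ref{conj: LZ} in full. What remains is the case where every point carries a direction of zero holomorphic sectional curvature; see Example \ref{ex: theta}.

The method applies to singular subvarieties as well, and gives the following.

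\begin{cor}
\label{cor: perverse}
Let \(X\) be as in Theorem \ref{thm: bisectional}, and let \(U\subset X\) be the open set where the holomorphic sectional curvature is negative. Then \(\chi(X,\cP)>0\) for every perverse sheaf \(\cP\) whose support meets \(U\).
\end{cor}

The weak inequality \(\chi(X,\cP)\ge0\) holds whenever \(\Omega_X\) is nef, by Liu-Maxim-Wang \cite{LMW}. Arapura-Mese-Patel \cite{AMP} recently showed that it is strict for sheaves of full support, provided that \(\chi(X)\ne0\). For locally symmetric spaces, see Akdenizli-Tran \cite{AT} and Akdenizli-Memariansorkhabi \cite{AM}.

\subsubsection*{\textnormal{\textbf{Interpretation via the fundamental group.}}}

By Eberlein \cite{Eberlein}, the universal cover of a closed nonpositively curved manifold has a Euclidean factor exactly when the fundamental group has a nontrivial normal abelian subgroup. So Theorem \ref{thm: main} says that, for nonpositively curved compact K\"ahler manifolds, such a subgroup is the only possible cause of \(\chi(X)=0\).

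On the other hand, the \(L^2\)-Betti numbers of \(X\) vanish outside the middle degree \cite{JZ, CX}, and so the middle one equals \((-1)^n\chi(X)\) by Atiyah's \(L^2\)-index theorem. Hence the universal cover either splits off a Euclidean factor or carries a nonzero \(L^2\)-harmonic \(n\)-form. Under negative curvature, the existence of such a form is due to Gromov.

\subsubsection*{\textnormal{\textbf{What is new in the proof.}}}

Gromov's nonvanishing argument needs a bounded primitive of the K\"ahler form on the universal cover, whereas nonpositive curvature only provides one of linear growth. We work instead on the bundle \(P\) of tangent lines to \(X\). Bloch and Gieseker \cite{BG} observed that if \(c_n(X)=0\), then the tautological class \(\xi\) on \(P\) violates the hard Lefschetz theorem. This is a contradiction when \(\Omega_X\) is ample. Here \(\xi\) is only nef, and two further steps are needed.

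The first is to locate the failure of hard Lefschetz. We show that \(c_n(X)=0\) forces a family of \(f\)-dimensional cones in the tangent spaces of \(X\), along which \(\xi\) has numerical dimension at most \(2f-2\). If \(\xi\) were semiample, this would follow from the decomposition theorem, as in de Cataldo and Migliorini's theory of semismall maps \cite{dCM02, dCM05}. Since \(\xi\) need not define a morphism, we give a numerical argument in Sections \ref{sec: nef} and \ref{sec: Chern}.

The second is to rule out such cones. By the K\"ahler symmetries, the bisectional curvature is the Levi form of the holomorphic sectional curvature, up to a constant. Integrating over a cone, we find in Sections \ref{sec: curvature} and \ref{sec: proof} that the numerical dimension is at least \(2f-1\). This bound is attained by products of curves, and it is exactly enough.

\section{Hodge theory of nef classes}
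\label{sec: nef}

In this section, we show that a cohomology class killed by a small power of a nef class is supported on subvarieties where that nef class degenerates. We fix a smooth projective variety \(P\), the class \(\alpha\) of a nef line bundle on \(P\), and a very ample divisor \(L\).

Section \ref{sec: hyperplane} contains two lemmas on hyperplane sections. Section \ref{sec: HR} treats big classes by means of the Hodge-Riemann relations. The two are combined in Section \ref{sec: supports}.

\subsection{Numerical dimension and hyperplane sections}
\label{sec: hyperplane}

For a subvariety \(Z\subset P\), set
\[
\nu(Z):=\max\{i\mid \alpha^i\cdot L^{\dim Z-i}\cdot Z>0\},\qquad e(Z):=2\dim Z-\nu(Z).
\]
These intersection numbers are nonnegative, and they are positive for all \(i\le\nu(Z)\) because \(mL-\alpha\) is nef for large \(m\). We have \(e(Z)\ge\dim Z\), with equality if and only if \(\alpha|_Z\) is big. The number \(\nu\) is constant in flat families. Finally, \(\nu(V)\le\nu(Z)\) for \(V\subset Z\), since \(V\) is a component of a proper intersection of \(Z\) with members of \(|mL|\) for large \(m\).

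\begin{lem}
\label{lem: countable}
Let \(Y\subset P\) be a subvariety. There is a countable set \(\cS\) of subvarieties of \(Y\) with the following property. For very general \(H\in|L|\), every subvariety \(V\subset Y\cap H\) with \(\nu(V)<\dim V\) lies in some \(Z\in\cS\) with \(e(Z)\ge e(V)+2\).
\end{lem}

\begin{proof}
The locus of integral subschemes in the Hilbert scheme of \(Y\) has countably many irreducible components. For each of them, take the closure of the union of the subvarieties it parametrizes. This defines \(\cS\). A very general \(H\) contains no member of \(\cS\), and meets each member of dimension at least \(2\) in an integral subscheme.

Given \(V\), choose a component \(\{V_b\}\) containing it, and let \(Z\in\cS\) be the corresponding subvariety. As \(Z\not\subset H\), we have \(t:=\dim Z-\dim V\ge1\).

Suppose \(t=1\). Then \(V=Z\cap H\), since \(\dim V\ge1\). For \(i=\nu(V)+1\le\dim V\) we get
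\[
\alpha^i\cdot L^{\dim Z-i}\cdot Z=\alpha^i\cdot L^{\dim V-i}\cdot V=0.
\]
Hence \(\nu(Z)=\nu(V)\) and \(e(Z)=e(V)+2\).

Suppose \(t\ge2\). It suffices to show that \(\nu(Z)\le\nu(V)+t\), and we may assume \(\nu(Z)>t\). Cut \(Z\) by general members of \(|L|\) down to a subvariety \(Z'\) of dimension \(\nu(Z)\). Then \(\alpha\) is big on \(Z'\), so by Kodaira's lemma it is big on every subvariety of \(Z'\) through a general point \(z\). This point lies on some \(V_b\), and a component \(V'\) of \(V_b\cap Z'\) through \(z\) has dimension at least \(\nu(Z)-t\). Therefore
\[
\nu(V)=\nu(V_b)\ge\nu(V')=\dim V'\ge\nu(Z)-t.\qedhere
\]
\end{proof}

The next lemma is a standard form of the weak Lefschetz theorem for singular varieties.

\begin{lem}
\label{lem: weak Lefschetz}
Let \(T\) be a Zariski closed subset of a subvariety \(Y\subset P\). For general \(H\in|L|\) and \(d>\dim Y\), intersection with \(H\) gives an injection
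\[
H_d(Y,T)\to H_{d-2}(Y\cap H,T\cap H).
\]
\end{lem}

\begin{proof}
Let \(\F\) be the extension by zero to \(Y\) of the constant sheaf on \(Y\setminus T\). The dual of our map is the composition
\[
H^{d-2}(Y\cap H,\F)\to H^d_{Y\cap H}(Y,\F)\to H^d(Y,\F),
\]
where the first arrow is the cup product with the Thom class of \(H\). A general \(H\) is transversal to a Whitney stratification of \((Y,T)\), so that this arrow is an isomorphism \cite[Proposition 5.4.13]{KS}. The second arrow is surjective, because Artin vanishing on the affine variety \(Y\setminus H\) gives \(H^d(Y\setminus H,\F)=0\).
\end{proof}

\subsection{Hodge-Riemann relations and big classes}
\label{sec: HR}

Let \(W\) be a smooth projective variety of dimension \(w\) with a morphism to \(P\). We keep the notation \(\alpha\) for the pullback to \(W\), and write
\[
\H^p(W):=H^{p,p}(W)\cap H^{2p}(W,\R),\qquad \H(W):=\bigoplus_p\H^p(W).
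\]
Viewing \(\alpha\) as an operator on \(\H(W)\), we define for \(k\ge0\) the graded \(\H(W)\)-module
\[
M_k(W):=\frac{\ker\alpha^{k+1}}{\ker\alpha^k+\alpha\cdot\ker\alpha^{k+2}}.
\]

\begin{thm}[Cattani-Kaplan \cite{CK}, Cattani-Kaplan-Schmid \cite{CKS}]
\label{thm: CKS}
Let \(A\) be an ample class on \(W\).
\begin{enumerate}
\item The pairing \(\int_W\alpha^kxy\) between \(M_k^p(W)\) and \(M_k^{w-k-p}(W)\) is perfect.
\item If \(j=w-k-2p\ge0\), then \(A^j:M_k^p(W)\to M_k^{p+j}(W)\) is an isomorphism.
\item If in addition \(x\in M_k^p(W)\) is nonzero and \(A^{j+1}x=0\) in \(M_k(W)\), then \((-1)^p\int_W\alpha^kA^jx^2>0\).
\end{enumerate}
\end{thm}

\begin{rmk}
The references state this for nilpotent orbits. By the classical Hodge-Riemann relations, \(\H(W)\) is a mixed Hodge structure of Hodge-Tate type, polarized by \(a\alpha+bA\) for all \(a,b>0\); see Cattani \cite{Cattani} for this dictionary. The \(M_k(W)\) are the primitive parts of the graded pieces of the weight filtration of \(\alpha\), and the theorem says that \(A\) polarizes them. Amini-Huh-Larson \cite{AHL} give an algebraic proof of these relative Lefschetz and Hodge-Riemann statements.
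\end{rmk}

The following filtration plays the role of the perverse filtration of a morphism.

\begin{defn}
For an integer \(s\), let \(C_s(W)\subset\H(W)\) be the \(\R[\alpha]\)-submodule generated by all classes \(x\in\H^p(W)\) such that
\[
\alpha^{k+1}x=0\quad\text{for some }k\ge0\text{ with }2(w-p)-k\ge s.
\]
\end{defn}

The filtration is decreasing, and \(C_s(W)=0\) for \(s>2w\). Since \(2(w-p)\) is the homological degree of \(x\), the submodule \(C_s\) is preserved by pushforward along morphisms over \(P\), and by pullback along birational ones. Restriction to a smooth divisor sends \(C_s\) to \(C_{s-2}\).

\begin{prop}
\label{prop: big}
Suppose that \(\alpha=\sum_{i=0}^ma_i[D_i]\) on \(W\), where \(a_i>0\), the \(\iota_i:D_i\hookrightarrow W\) are smooth prime divisors, and \(D_0\) is ample. Then
\[
C_s(W)=\sum_i\iota_{i*}C_s(D_i)\quad\text{for all }s>w.
\]
\end{prop}

\begin{proof}
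Put \(A=[D_0]\). Fix \(p,k\ge0\) with \(2(w-p)-k=s\), so that \(j:=w-k-2p=s-w\ge1\). By Theorem \ref{thm: CKS}, the form
\[
q(x,y):=\int_W\alpha^kA^jxy
\]
is nondegenerate on \(M_k^p(W)\). Let \(G\subset\H^p(W)\) be spanned by the classes \(\iota_{i*}y\), where \(y\in\H^{p-1}(D_i)\) and \(\alpha^{k+1}y=0\). Each such \(y\) lies in \(C_s(D_i)\). We claim that \(G\) surjects onto \(M_k^p(W)\).

Let \(x\in\H^p(W)\cap\ker\alpha^{k+1}\) be \(q\)-orthogonal to \(G\), and let \(x_i\in M_k^p(D_i)\) be the class of \(x|_{D_i}\). By the projection formula, \(A^jx_i\) pairs to zero with \(M_k^{p-1}(D_i)\). Hence \(A^jx_i=0\), by Theorem \ref{thm: CKS}(1) on \(D_i\). Since \(\dim D_i-k-2p=j-1\), part (3) gives
\[
(-1)^p\int_{D_i}\alpha^kA^{j-1}x^2\ge0,
\]
with equality only if \(x_i=0\). The sum of these numbers with weights \(a_i\) is
\[
(-1)^p\int_W\alpha^{k+1}A^{j-1}x^2=0.
\]
In particular \(x_0=0\). Therefore \(q(x,y)=\int_{D_0}\alpha^kA^{j-1}xy=0\) for all \(y\in M_k^p(W)\), and \(x\) vanishes in \(M_k^p(W)\). This proves the claim.

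Thus every class in \(\H^p(W)\cap\ker\alpha^{k+1}\) is congruent modulo \(G\) to a sum \(x'+\alpha x''\), where \(x'\in\H^p(W)\) and \(x''\in\H^{p-1}(W)\) satisfy \(\alpha^kx'=0\) and \(\alpha^{k+2}x''=0\). Both \(x'\) and \(x''\) lie in \(C_{s+1}(W)\). We obtain
\[
C_s(W)=C_{s+1}(W)+\sum_i\iota_{i*}C_s(D_i),
\]
and conclude by descending induction on \(s\).
\end{proof}

The idea of adding up Hodge-Riemann inequalities over divisors is used in degree two by Shenfeld-van Handel \cite{SvH} for polytopes, and by Hu-Xiao \cite{HX} for nef classes.

\subsection{Supports}
\label{sec: supports}

We say that a homology class on \(Y\) is \textit{supported} on a closed subset \(T\) if it comes from \(H_*(T)\). On smooth projective varieties, we identify cohomology with homology by Poincar\'e duality.

\begin{prop}
\label{prop: supports}
Let \(Y\subset P\) be a subvariety, \(g:W\to Y\) a morphism from a smooth projective variety, and \(x\in C_s(W)\). Then \(g_*x\in H_*(Y)\) is supported on a finite union of subvarieties \(Z\subset Y\) with \(e(Z)\ge s\).
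\end{prop}

\begin{proof}
We use induction on \(\dim Y\). We may assume that \(g\) is surjective and that \(s>e(Y)\). Given a resolution \(\widetilde Y\to Y\), pull \(x\) back to a smooth birational model of \(W\) which maps to \(\widetilde Y\), and push it forward to \(\widetilde Y\). This preserves \(C_s\) and does not change \(g_*x\). So we may take \(g\) to be any resolution of \(Y\), and then \(w=\dim Y\le e(Y)<s\). If \(w=0\), then \(C_s(W)=0\). Assume from now on that \(w>0\).

Suppose first that \(\alpha|_Y\) is big. By Kodaira's lemma, there is a resolution \(W\) on which \(\alpha\) is the sum of an ample \(\mathbb Q\)-divisor and an effective \(\mathbb Q\)-divisor with simple normal crossing support. Then Proposition \ref{prop: big} applies. As \(\dim g(D_i)<w\), we are done by induction.

Suppose now that \(\alpha|_Y\) is not big. Then \(e(Y)\ge w+1\), so \(s\ge w+2\). Capping with \(\alpha\) preserves supports, so we may assume that \(x\in\H^p(W)\) is one of the generators of \(C_s(W)\). Its homological degree is then \(d=2(w-p)\ge s>w\).

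Take \(\cS\) and a very general \(H\) as in Lemma \ref{lem: countable}. We may also assume that \(W_H:=g^{-1}(H)\) is smooth, and that Lemma \ref{lem: weak Lefschetz} holds for each of the countably many finite unions of members of \(\cS\). On every component of \(W_H\), the restriction of \(x\) lies in \(C_{s-2}\). By induction, \(g_*(x|_{W_H})\in H_{d-2}(Y\cap H)\) is supported on finitely many subvarieties \(V\subset Y\cap H\) with
\[
e(V)\ge s-2\ge w>\dim V.
\]
In particular \(\nu(V)<\dim V\), so each \(V\) lies in some \(Z\in\cS\) with \(e(Z)\ge s\). Let \(T\) be the union of these finitely many \(Z\).

By naturality of the cap product with the Thom class, the intersection of \(g_*x\) with \(H\) is \(g_*(x|_{W_H})\). This class vanishes in \(H_{d-2}(Y\cap H,T\cap H)\). By Lemma \ref{lem: weak Lefschetz}, \(g_*x\) vanishes in \(H_d(Y,T)\), which means that it is supported on \(T\).
\end{proof}

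\section{Top Chern classes of nef vector bundles}
\label{sec: Chern}

We now insert Proposition \ref{prop: supports} into the argument of Bloch and Gieseker, in place of the hard Lefschetz theorem. Let \(E\) be a nef vector bundle of rank \(n\) on a smooth projective variety \(Y\) of dimension \(n\ge1\). Recall that every Schur polynomial of degree \(n\) in the Chern classes of \(E\) is nonnegative, by Fulton-Lazarsfeld \cite{FL} and Demailly-Peternell-Schneider \cite[Theorem 2.5]{DPS}. In particular \(c_n(E)\ge0\).

Let \(\pi:P\to Y\) be the bundle of lines in \(E^*\), and let \(\xi:=c_1(\O_P(1))\). This class is nef, and we use the notation of Section \ref{sec: nef} with \(\alpha=\xi\).

\begin{thm}
\label{thm: Chern}
If \(c_n(E)=0\), then there are an integer \(1\le f\le n\) and a subvariety \(Z\subset P\) such that
\[
\pi(Z)=Y,\qquad \dim Z=n+f-1,\qquad \nu(Z)\le2f-2.
\]
\end{thm}

\begin{proof}
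Consider the tautological sequence
\[
0\to K\to\pi^*E\to\O_P(1)\to0
\]
and the class \(a:=c_{n-1}(K)\in\H^{n-1}(P)\). Then \(\xi a=\pi^*c_n(E)=0\). Since \(\dim P=2n-1\), this says that \(a\in C_{2n}(P)\). By Proposition \ref{prop: supports} for the identity of \(P\), the class \(a\) is supported on a finite union of subvarieties \(Z\) with \(e(Z)\ge2n\).

On a fiber of \(\pi\), the class \(a\) restricts to \((-\xi)^{n-1}\ne0\). So this union meets every fiber, and one of the \(Z\) surjects onto \(Y\). Writing \(\dim Z=n+f-1\), the inequality \(2\dim Z-\nu(Z)\ge2n\) becomes \(\nu(Z)\le2f-2\).
\end{proof}

\section{Curvature along cones of tangent vectors}
\label{sec: curvature}

The results of this section concern the curvature tensor \(R\) of a K\"ahler metric at a single point. Let \(T\) be the holomorphic tangent space at that point. By the K\"ahler symmetries, the formula
\[
Q(ab,cd):=-R(a,\bar c,b,\bar d)
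\]
defines a Hermitian form on \(\Sym^2T\). We set
\[
B(u,v):=Q(uv,uv),\qquad h(v):=B(v,v).
\]
Nonpositive bisectional curvature means that \(B\ge0\), and negative holomorphic sectional curvature means that \(h(v)>0\) for \(v\ne0\). The Ricci curvature in the direction \(v\) is \(-\sum_iB(e_i,v)\) for a unitary basis \((e_i)\). We write \(B_v\) for the Hermitian form \(u\mapsto B(u,v)\) on \(T\).

\subsection{The rank of the bisectional curvature}

The following estimate is the geometric input of the proof. For \(C=T\) and \(B\ge0\), it is due to Brunebarbe-Klingler-Totaro \cite{BKT}.

\begin{prop}
\label{prop: rank}
Assume that \(h(v)>0\) for all \(v\ne0\). Let \(C\subset T\) be an irreducible algebraic cone of dimension \(f\ge1\). Then \(\rank B_v\ge f\) for all \(v\) in a nonempty Euclidean open subset of \(C\).
\end{prop}

\begin{proof}
Since \(h(v)=Q(v^2,v^2)\), the Levi form of \(h\) at \(v\) is
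\[
u\mapsto Q(2uv,2uv)=4B(u,v).
\]
So it suffices to find a smooth point of \(C\) at which this Levi form is nondegenerate on the tangent space of \(C\).

We have \(h(\lambda v)=|\lambda|^4h(v)\), so that \(h\) is a smooth Hermitian metric on \(\O(-2)\) over the projective space of lines in \(T\). Hence \(\eta:=\frac{i}{2\pi}\partial\bar\partial\log h\) descends to a smooth form representing \(c_1(\O(2))\), and
\[
\int_{\P(C)}\eta^{f-1}=2^{f-1}\deg\P(C)\ne0.
\]
Therefore \(\eta\) is nondegenerate on \(\P(C)\) at some smooth point \([v]\). Equivalently, the kernel of \(\partial\bar\partial\log h\) on \(T_vC\) is the radial line \(\C v\). Now
\[
\partial\bar\partial h=h\cdot\left(\partial\bar\partial\log h+\partial\log h\wedge\bar\partial\log h\right),
\]
and \(\partial\log h\) takes the value \(2\) on the radial vector \(v\). Thus \(\partial\bar\partial h\) is block diagonal for the decomposition
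\[
T_vC=\C v\oplus\left(T_vC\cap\ker\partial\log h\right),
\]
and both blocks are nondegenerate.
\end{proof}

\subsection{Sectional curvature and Ricci curvature}

To pass from Theorem \ref{thm: bisectional} to Theorem \ref{thm: main}, we use an elementary inequality, of the kind that appears for surfaces in Mostow-Siu \cite{MS}.

\begin{lem}
\label{lem: sectional}
If the sectional curvature is nonpositive at the point, then \(B\ge0\) and
\[
B(u,v)^2\le h(u)h(v)\quad\text{for all }u,v\in T.
\]
If moreover the Ricci curvature is negative there, then so is the holomorphic sectional curvature.
\end{lem}

\begin{proof}
For \(x,y\in T\), the K\"ahler symmetries give
\[
R(x+\bar x,\,y+\bar y,\,y+\bar y,\,x+\bar x)=2\Real Q(x^2,y^2)-2Q(xy,xy),
\]
and the left hand side is nonpositive. Applying this to \(y\) and to \(iy\), we get
\[
|\Real Q(x^2,y^2)|\le Q(xy,xy).
\]
In particular \(B\ge0\). Now take \(x=v+tu\) and \(y=v-tu\) with \(t\) real, and put \(s_\pm=v^2\pm t^2u^2\). Then \(xy=s_-\), \(x^2=s_++2tuv\) and \(y^2=s_+-2tuv\). Hence
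\[
\Real Q(x^2,y^2)=Q(s_+,s_+)-4t^2B(u,v),
\]
and so
\[
4t^2B(u,v)\le Q(s_+,s_+)+Q(s_-,s_-)=2h(v)+2t^4h(u).
\]
As this holds for all \(t\), we obtain \(B(u,v)^2\le h(u)h(v)\). Finally, if \(h(v)=0\), then \(B(u,v)=0\) for all \(u\), so the Ricci curvature vanishes in the direction \(v\).
\end{proof}

\section{Proof of Theorems \ref{thm: main} and \ref{thm: bisectional}}
\label{sec: proof}

We prove a slightly more general statement, which will also cover singular subvarieties. For a Hermitian holomorphic vector bundle \(F\) on \(Y\) with Chern curvature \(\Theta_F\), put
\[
B_v(u):=-\langle\Theta_F(u,\bar u)v,v\rangle,\qquad u\in T_{Y,y},\ v\in F_y.
\]
The bundle is \textit{Griffiths seminegative} if all the forms \(B_v\) are semipositive. For the tangent bundle of a K\"ahler metric, this notation agrees with Section \ref{sec: curvature}.

\begin{prop}
\label{prop: main}
Let \(Y\) be a smooth projective variety of dimension \(n\ge1\), and let \(F\) be a Griffiths seminegative Hermitian bundle of rank \(n\) on \(Y\). Suppose that over a nonempty Euclidean open set \(U\subset Y\), the Hermitian holomorphic bundle \(F\) is the tangent bundle of a K\"ahler metric with negative holomorphic sectional curvature. Then \(c_n(F^*)>0\).
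\end{prop}

\begin{proof}
Let \(\pi:P\to Y\) be the bundle of lines in \(F\), and let \(\theta\) be the Chern form of the induced metric on \(\O_P(1)\). At a point \((y,[v])\), in a holomorphic frame of \(F\) which is normal at \(y\), the form \(\theta\) is the direct sum of a positive multiple of \(B_v\) on \(T_{Y,y}\) and the Fubini-Study form on the fiber. Hence \(\theta\ge0\), the bundle \(E=F^*\) is nef, and
\begin{equation}
\label{eqn: kernel}
\dim\ker\theta_{(y,[v])}=n-\rank B_v.
\end{equation}

We know that \(c_n(E)\ge0\). Suppose that \(c_n(E)=0\), and take \(Z\) and \(f\) as in Theorem \ref{thm: Chern}. Over a dense Zariski open subset of \(Y\), the fiber \(Z_y\) has pure dimension \(f-1\), and none of its components lies in the singular locus of \(Z\). Choose such a point \(y\) in \(U\), and apply Proposition \ref{prop: rank} to the cone over a component of \(Z_y\). We find a smooth point \((y,[v])\) of \(Z\) with \(\rank B_v\ge f\).

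Since \(\theta\) is semipositive, the kernel of \(\theta|_Z\) is contained in the kernel of \(\theta\). By \eqref{eqn: kernel}, the rank of \(\theta|_Z\) at our point is at least
\[
(n+f-1)-(n-f)=2f-1.
\]
If \(\omega\) is a K\"ahler form in the class of \(L\), it follows that
\[
\xi^{2f-1}\cdot L^{n-f}\cdot Z=\int_Z\theta^{2f-1}\wedge\omega^{n-f}>0,
\]
because the integrand is nonnegative everywhere and positive somewhere. Thus \(\nu(Z)\ge2f-1\), which contradicts the choice of \(Z\).
\end{proof}

The last ingredient is the structure theorem mentioned in the introduction. Wu and Zheng proved it for real analytic metrics, and Liu proved it in general.

\begin{thm}[\cite{WZ, Liu}]
\label{thm: Liu}
Let \(X\) be a compact K\"ahler manifold with nonpositive bisectional curvature, and let \(r\) be the maximal rank of its Ricci form. Then a finite \'etale cover of \(X\) is a holomorphic bundle of flat tori over a compact K\"ahler manifold of dimension \(r\) with ample canonical bundle, and its metric is locally a product.
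\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: bisectional}]
At a point where \(h>0\), the Ricci curvature is negative, because \(B\ge0\). By Theorem \ref{thm: Liu}, \(K_X\) is ample, so \(X\) is projective. Proposition \ref{prop: main} for \(F=T_X\) gives
\[
(-1)^n\chi(X)=c_n(\Omega_X)>0.
\]
By Pieri's rule, any product of Chern classes of total degree \(n\) is \(c_n\) plus a nonnegative combination of Schur polynomials. Since \(\Omega_X\) is nef, each of its Chern numbers is therefore at least \(c_n(\Omega_X)\), an inequality due to Li-Zheng \cite{LZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Lemma \ref{lem: sectional}, the bisectional curvature is nonpositive. Assume (2). The same lemma shows that the holomorphic sectional curvature is quasi-negative, so (1) follows from Theorem \ref{thm: bisectional}. Theorem \ref{thm: Liu} gives (3). A Euclidean factor would make the Ricci form degenerate everywhere, so (4) holds as well.

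If (2) fails, then \(r<n\) in Theorem \ref{thm: Liu}. A finite cover of \(X\) is then a bundle of flat tori of positive dimension, which is locally a metric product. So \(\chi(X)=0\), the canonical bundle is not ample, and the universal cover has a Euclidean factor. Thus (1), (3) and (4) all fail.
\end{proof}

\section{Application to singular subvarieties and branched covers}
\label{sec: applications}

In this section we prove Corollary \ref{cor: perverse} and apply it to finite covers. We then give examples which show the limits of the method.

\subsection{Euler characteristics of perverse sheaves}

Let \(X\) and \(U\) be as in Corollary \ref{cor: perverse}; we have seen that \(X\) is projective. For a subvariety \(V\subset X\) of dimension \(d\), choose a resolution \(\mu:\widetilde V\to V\) on which the tangent bundle of the smooth locus extends to a subbundle \(F_V\subset\mu^*T_X\). The integer
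\[
\gamma(V):=\int_{\widetilde V}c_d(F_V^*)
\]
is \((-1)^d\) times the degree of the Chern-Mather class of \(V\). For smooth \(V\), it equals \((-1)^d\chi(V)\).

\begin{thm}
\label{thm: Mather}
We have \(\gamma(V)\ge0\) for every subvariety \(V\subset X\), and \(\gamma(V)>0\) if \(V\) meets \(U\).
\end{thm}

\begin{proof}
This is clear for \(d=0\). Curvature decreases in holomorphic subbundles, so \(F_V\) is Griffiths seminegative for the induced metric. Hence \(F_V^*\) is nef and \(\gamma(V)\ge0\). If \(V\) meets \(U\), there is a nonempty open subset of the smooth locus of \(V\cap U\) over which \(\mu\) is an isomorphism. There \(F_V\) is the tangent bundle of the induced K\"ahler metric, whose holomorphic sectional curvature is negative by the Gauss equation. So Proposition \ref{prop: main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: perverse}]
Write the characteristic cycle of \(\cP\) as \(\sum_Vm_V[T_V^*X]\). Since \(\cP\) is perverse, all \(m_V\) are nonnegative, and \(m_V>0\) when \(V\) is a component of the support. The Dubson-Kashiwara index formula (see \cite[Chapter IX]{KS} and \cite{LMW}) reads
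\begin{equation}
\label{eqn: index}
\chi(X,\cP)=\sum_Vm_V\,\gamma(V).
\end{equation}
By Theorem \ref{thm: Mather}, every term is nonnegative and at least one is positive.
\end{proof}

Arapura-Mese-Patel \cite{AMP} proved that a finite cover \(X'\to X\) of degree \(m\), with \(X'\) smooth, satisfies \((-1)^n\chi(X')\ge m(-1)^n\chi(X)\) when \(\Omega_X\) is nef. They note that a criterion for equality would require further input. In our setting the criterion is the expected one.

\begin{cor}
Let \(\phi:X'\to X\) be a finite surjective morphism of degree \(m\) from a smooth variety. If the branch locus of \(\phi\) meets \(U\), then
\[
(-1)^n\chi(X')>m(-1)^n\chi(X).
\]
In particular, when \(U=X\), we have \(\chi(X')=m\chi(X)\) if and only if \(\phi\) is \'etale.
\end{cor}

\begin{proof}
The complex \(\cP=\phi_*\R_{X'}[n]\) is perverse, with \(m_X=m\). The number of points in the fibers of \(\phi\) drops along the branch locus, so \(\phi_*\R_{X'}\) is not locally constant on \(U\). Hence \(m_V>0\) for some \(V\ne X\) meeting \(U\). Now apply \eqref{eqn: index} and Theorem \ref{thm: Mather}.
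\end{proof}

\subsection{Boundary examples}

The first two examples show that neither of the two estimates compared in the proof of Proposition \ref{prop: main} can be improved.

\begin{ex}[Products of curves]
Let \(X=C_1\times\dots\times C_n\) be a product of compact hyperbolic curves. For a set \(I\) of \(f\) indices, let \(Z\subset P\) consist of the lines in \(\bigoplus_{i\in I}T_{C_i}\). Then \(\xi|_Z\) is pulled back from a big class on a \(\P^{f-1}\)-bundle over \(\prod_{i\in I}C_i\). Thus \(\nu(Z)=2f-1\), and the lower bound is attained for every \(f\).
\end{ex}

\begin{ex}[A nef bundle with vanishing top Chern class]
The bundle \(E=\Omega_{\P^3}(2)\) is globally generated, with total Chern class \(1+2H+2H^2\). So \(\det E\) is ample, yet \(c_3(E)=0\). Here \(P\) is the variety of pointed lines in \(\P^3\), and \(\xi\) is pulled back from an ample class on the four-dimensional Grassmannian of lines. Thus \(\nu(P)=4=2f-2\) with \(f=3\). A proper subvariety \(Z\) dominating \(\P^3\) has \(f\le2\) and \(\nu(Z)\ge\dim Z-1=f+1>2f-2\). Hence the upper bound in Theorem \ref{thm: Chern} is sharp. The example also shows that Conjecture \ref{conj: LZ} has no analogue for arbitrary semipositive bundles.
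\end{ex}

\begin{ex}[Hypersurfaces in abelian varieties]
\label{ex: theta}
Let \(X\) be a smooth ample divisor in an abelian variety of dimension \(n+1\ge3\), with the metric induced by a flat one. Then \(B(u,v)=|q(u,v)|^2\), where \(q\) is the second fundamental form. Every \(B_v\) has rank at most one, and \(h\) vanishes on the isotropic vectors of \(q\), which exist at every point. The hypotheses of Conjecture \ref{conj: LZ} hold, and so does its conclusion, since \(c_n(\Omega_X)=K_X^n>0\). But \(\xi\) is not big, so \(Z=P\) already satisfies the conclusion of Theorem \ref{thm: Chern}. The remaining case of the conjecture therefore needs a finer criterion for the vanishing of \(c_n\).
\end{ex}

\end{document}
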